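\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,url}
\usepackage{hyperref}

\newcommand\R{{\mathbf R}}
\newcommand\CC{{\mathbf C}}
\newcommand\Z{{\mathbf Z}}
\renewcommand\P{{\mathbf P}}
\newcommand\E{{\mathbf E}}
\newcommand\ep{\epsilon}
\newcommand\ii{{\mathrm i}}
\newcommand\mm{{\mathfrak m}}
\newcommand\Bi{{\mathbf i}}
\newcommand\cB{{\mathcal B}}
\newcommand\cT{{\mathcal T}}
\newcommand\cY{{\mathcal Y}}
\newcommand\cV{{\mathcal V}}
\newcommand\cW{{\mathcal W}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\cR{{\mathcal R}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\dist{\operatorname{dist}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{condition}{Condition}
\theoremstyle{remark}
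\newtheorem{remark}[subsection]{Remark}

\begin{document}

\title[Universality at exponentially small scales]{Universality at exponentially small scales for random symmetric matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 15B52, 60G55}

\begin{abstract}
Let $X_n$ be an $n$ by $n$ symmetric matrix whose entries on and above the diagonal are iid copies of a sub-Gaussian random variable of zero mean and unit variance, for instance a random sign. We show that the Wigner--Dyson--Mehta law holds for $X_n$ down to exponentially small scales: in the bulk, each local correlation measure agrees with its GOE limit, up to a factor $1+o(1)$, on all boxes whose sides are at least $e^{-cn}$. In particular, $\P(\sigma_n(X_n)\le \ep n^{-1/2})=(2/\pi+o(1))\ep$ for $e^{-cn}\le\ep=o(1)$. We also show that $n$ times the smallest gap between the eigenvalues of $X_n$ has limiting distribution function $1-e^{-x^2/16}$. The main step is to prove that, to exponential accuracy, a few discrete rows act on the resolvent like a smooth perturbation of a corner of the matrix.
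\end{abstract}

\maketitle

\section{Introduction}

Let $X_n$ be an $n$ by $n$ real symmetric matrix whose entries $x_{ij}$, $i\le j$, are iid copies of a random variable $\xi$. The example to keep in mind is the Bernoulli case $\xi=\pm1$. How close can an eigenvalue of $X_n$ come to a given point, or to another eigenvalue? When $\xi$ is discrete, it is already difficult to bound the least singular value $\sigma_n$ from below. Polynomial bounds were obtained independently by Vershynin \cite{Ver} and by Nguyen.

\begin{theorem}\cite{Ng}
Let $\xi$ have zero mean and unit variance, and let $F_n$ be a deterministic symmetric matrix with entries of size $n^{O(1)}$. For each $B>0$ one can find $A>0$ with
$$\P(\sigma_n(F_n+X_n)\le n^{-A})\le n^{-B}.$$
\end{theorem}

From now on we take $F_n=0$ and make the following assumption.

\begin{condition}\label{cond}
The random variable $\xi$ is sub-Gaussian, with zero mean and unit variance.
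\end{condition}

In this setting the correct order of magnitude was found by Campos, Jenssen, Michelen and Sahasrabudhe.

\begin{theorem}\cite[Theorem 1.1]{CJMS2}\label{thm:CJMS}
There are $C,c>0$ such that for all $\ep\ge0$,
$$\P(\sigma_n(X_n)\le \ep n^{-1/2})\le C\ep+e^{-cn}.$$
\end{theorem}

For the case $\ep=0$ see also \cite{CTV,CJMS1} and the recent preprints \cite{LYY,OAI}. For matrices without symmetry, the sharp form of this estimate is the subject of the Spielman--Teng conjecture; see Sah, Sahasrabudhe and Sawhney \cite{SSS} and the subsequent works \cite{HC,Go}.

Behind such estimates lies the belief that, on any scale which is not exponentially small, the spectrum of $X_n$ behaves like that of the Gaussian orthogonal ensemble (GOE). To make this precise, let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of
$$H=H_n:=\sqrt n\,X_n .$$
Their density near the point $un$, $|u|<2$, is $\varrho(u):=\frac1{2\pi}\sqrt{4-u^2}$. The $k$-point {\it correlation measure} is
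$$\rho_k(Q):=\E\,\#\{(i_1,\dots,i_k)\text{ distinct}:(\lambda_{i_1},\dots,\lambda_{i_k})\in Q\},\qquad Q\subset\R^k,$$
and its rescaling at $u$ is
$$\rho_k^u(Q):=\rho_k\big((un,\dots,un)+Q/\varrho(u)\big).$$
Let $R_k$ be the $k$-point correlation function of the $\mathrm{Sine}_1$ process, the bulk limit of the GOE, normalized so that $R_1=1$. After a long line of work, Bourgade, Erd\H{o}s, Yau and Yin proved the Wigner--Dyson--Mehta conjecture in the sense of vague convergence.

\begin{theorem}\cite{BEYY}\label{thm:BEYY}
For every $\kappa>0$ and every continuous, compactly supported function $F$ on $\R^k$, we have $\int F\,d\rho_k^u\to\int FR_k$ uniformly in $|u|\le2-\kappa$.
\end{theorem}

For Gaussian matrices the correlation functions converge pointwise \cite{Me}. For discrete matrices $\rho_k$ is atomic, so pointwise convergence cannot hold literally (see the discussion in \cite{TV}). The question is then how small a set can be and still receive the right mass. Quantitative versions of Theorem \ref{thm:BEYY}, such as \cite{LSY}, have polynomial error terms and do not see superpolynomially small sets. The results of \cite{ESY,MS} on arbitrarily small scales need a smooth density. Theorem \ref{thm:CJMS} reaches exponential scales, but it is an upper bound and concerns a single eigenvalue.

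Our main result answers the question for all correlation functions. By a {\it box} we mean a product of bounded intervals.

\begin{theorem}[Main theorem]\label{thm:main}
Assume Condition \ref{cond}. For every $k\ge1$ and $\kappa>0$ there is $c>0$ such that, for every fixed $T>0$,
$$\rho_k^u(Q)=(1+o(1))\int_QR_k(x)\,dx$$
uniformly over $|u|\le2-\kappa$ and over all boxes $Q\subset[-T,T]^k$ whose sides are at least $e^{-cn}$.
\end{theorem}

\begin{remark}
The error is multiplicative, also for boxes on the diagonals, where $R_k$ vanishes. Thus level repulsion holds with the GOE exponents and the GOE constants at all these scales. The range is optimal up to the value of $c$: a Bernoulli matrix has two equal rows with probability at least $2^{-n}$, so $\rho_1(\{0\})\ge2^{-n}$. We do not determine the best $c$.
\end{remark}

Our first application is the asymptotic form of Theorem \ref{thm:CJMS}. Let $F_1(\ep)$ be the probability that $\mathrm{Sine}_1$ has a point in $[-\ep/\pi,\ep/\pi]$. Then $F_1(\ep)\le2\ep/\pi$ and $F_1(\ep)=2\ep/\pi+O(\ep^3)$.

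\begin{corollary}\label{cor:lsv}
Assume Condition \ref{cond}. There is $c>0$ such that, uniformly in $\ep\ge0$,
$$\P(\sigma_n(X_n)\le\ep n^{-1/2})=(1+o(1))F_1(\ep)+O(e^{-cn}).$$
\end{corollary}

As $2/\pi<1$, symmetric matrices satisfy the Spielman--Teng bound $\ep+e^{-cn}$ for large $n$.

Our second application concerns the smallest gaps. Their limiting law was found by Ben Arous and Bourgade \cite{BB} for the GUE and by Feng, Tian and Wei \cite{FTW} for the GOE. In the bulk, Bourgade \cite{Bo} proved universality under a smoothness assumption on the entries, and Zhang \cite{Zh} treated complex Hermitian matrices whose entries take sufficiently many values. These results do not cover Bernoulli matrices, for which tail bounds were given in \cite{NTV,CJMS2}. The estimate behind Theorem \ref{thm:main} gives the limiting law, over the whole spectrum.

\begin{corollary}\label{cor:gap}
Assume Condition \ref{cond}, and let $\theta_1\le\dots\le\theta_n$ be the eigenvalues of $X_n$. The points $\big(\theta_j/\sqrt n,\ n(\theta_{j+1}-\theta_j)\big)$, $1\le j<n$, converge in distribution to the Poisson process on $[-2,2]\times[0,\infty)$ with intensity
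$$d\nu=\frac1{48\pi}(4-u^2)^{3/2}\,x\,du\,dx .$$
Moreover, for every $x\ge0$,
$$\P\big(n\min_j(\theta_{j+1}-\theta_j)>x\big)\to e^{-x^2/16}.$$
\end{corollary}

{\bf Notation}. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_2$ for the Hilbert--Schmidt norm, and $\ii=\sqrt{-1}$. For $I\subset[n]$, $v_I$ is the restriction of a vector to $I$, $V_I$ consists of the rows of $V$ indexed by $I$, and $H^{(I)}$ is $H$ with the rows and columns in $I$ removed. The space of real symmetric matrices supported on $I\times I$ is $\Sym(I)$. For $x\in\R^k$ set
$$\Delta(x):=\prod_{a<b}|x_a-x_b|,\qquad \mm(x):=\prod_{a<b}\min(1,|x_a-x_b|).$$
We write $\Delta(Q),\mm(Q),R_k(Q)$ for the integrals of these functions over $Q$. The letters $g,g'$ denote standard Gaussian vectors or matrices, independent of everything else.

Throughout, $n$ is large. The constants $C,c>0$ may change from line to line, and may depend on $\xi$ and on the fixed parameters. If $|I|=O(1)$, then $H^{(I)}$ is a copy of $H_{n-|I|}$ multiplied by $1+O(1/n)$, and we apply our results to such minors without comment. We use freely the bound $\P(\|X_n\|>C\sqrt n)\le e^{-n}$ and the Hanson--Wright inequality \cite{RVHW}.

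\section{The approach to prove Theorem \ref{thm:main}}

Let $\cB_\kappa:=[-(2-\kappa)n,(2-\kappa)n]$. We will show that, up to an exponentially small error, $\rho_k$ has a bounded and H\"older continuous density with respect to $\mm$, with constants independent of $n$.

\begin{theorem}[Regularity]\label{thm:reg}
For $k\ge1$ and $\kappa>0$ there are $C,c>0$ and $0<\gamma<1$ such that the following holds. If $1/n\le h\le1$ and $Q,Q'$ are boxes inside one cube of side $h$ in $\cB_\kappa^k$, then
\begin{align}
\rho_k(Q)&\le C\mm(Q)+e^{-cn},\label{eq:upper}\\
|\rho_k(Q)\mm(Q')-\rho_k(Q')\mm(Q)|&\le Ch^\gamma\,\mm(Q)\mm(Q')+e^{-cn}.\label{eq:holder}
\end{align}
\end{theorem}

The $k$ sides of the cube may lie far from each other. This will be needed for Corollary \ref{cor:gap}.

We recall some facts about $R_k$. It is a Pfaffian whose kernel is bounded and tends to zero at infinity \cite{Me}. In particular $R_k\le(Ck)^{k/2}$ by Hadamard's inequality, and distant groups of points decorrelate. Also
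\begin{equation}\label{eq:R2}
R_2(x,y)=\frac{\pi^2}6|x-y|+O(|x-y|^2).
\end{equation}
By \cite[Theorem 1.1]{DHLM}, the configuration of $\mathrm{Sine}_1$ outside a bounded interval determines the number of points inside. Their conditional density is proportional to $\Delta(x)\prod_aw(x_a)$, where $w$ is positive and continuous in the interior of the interval. Apply this to $[-T-k,T+k]$, which contains at least $k$ points with positive probability. We get
\begin{equation}\label{eq:lower}
R_k\ge c_T\,\mm\qquad\text{almost everywhere on }[-T,T]^k .
\end{equation}

\begin{proof}(of Theorem \ref{thm:main}, assuming Theorem \ref{thm:reg})
Put $\mm^u(Q):=\mm(Q/\varrho(u))$, which is comparable to $\mm(Q)$. Fix a small $h$, and cover $[-T,T]^k$ by finitely many disjoint cubes of side $h$. If a box $Q$ lies in one of these cubes $Q'$, then \eqref{eq:holder} gives
$$\rho_k^u(Q)=\rho_k^u(Q')\frac{\mm^u(Q)}{\mm^u(Q')}+O(h^\gamma\mm(Q))+O_h(e^{-cn}).$$
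Let $n\to\infty$ with $u$ and $Q$ fixed. By Theorem \ref{thm:BEYY}, the same relation holds for $R_k$, without the last term, for every $u$ and $Q$. Subtract the two relations, and use that $\rho_k^u(Q')\to R_k(Q')$ uniformly in $u$. After summing over the cubes we obtain, for all boxes $Q\subset[-T,T]^k$,
$$|\rho_k^u(Q)-R_k(Q)|\le(Ch^\gamma+o(1))\mm(Q)+O_{h,T}(e^{-cn}).$$
If the sides of $Q$ are at least $e^{-cn/2k^2}$, the last term is $o(\mm(Q))$. As $h$ is arbitrary, \eqref{eq:lower} finishes the proof.
\end{proof}

The proof of Theorem \ref{thm:reg} has two steps.

\begin{itemize}
\item {\it Step 1}. We may add to a corner of $H$ a perturbation with a smooth conditional density, and change the joint law of a few resolvent entries only by an exponentially small amount.
\item {\it Step 2}. Averaging over a $k$ by $k$ corner of any symmetric matrix produces the Vandermonde factor for $k$ eigenvalues.
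\end{itemize}

For Step 1, let $I_1,\dots,I_p\subset[n]$ be nonempty sets, not necessarily disjoint, with $\sum_b|I_b|\le k$. Let $0<\eta,s\le1$. Let $Z_1,\dots,Z_p$ be nonempty subsets of $\cB_\kappa+\ii\eta$, at distance at least $s$ from each other, with at most $2k$ points in total. For $W=(W_1,\dots,W_p)$ in $\cW:=\prod_b\Sym(I_b)$, set
$$G(W):=\Big(\eta\,\big[(H+nW_b-z)^{-1}\big]_{I_b\times I_b}\Big)_{b\le p,\ z\in Z_b}.$$

\begin{theorem}[Step 1]\label{thm:step1}
There are $C,c_0>0$, depending only on $k,\kappa,\xi$, and a random function $f\ge0$ on $\cW$, defined jointly with $H$, such that $\E\|f\|_{C^1}^2\le Cs^{-C}$ and
$$\Big|\E\,\Psi(G(0))-\E\int_{\cW}f(W)\Psi(G(W))\,dW\Big|\le\eta^{-2}e^{-c_0n}$$
for every $1$-Lipschitz function $\Psi$ with $|\Psi|\le1$.
\end{theorem}

Step 2 is deterministic. Let $H$ be any real symmetric $n$ by $n$ matrix and let $I\subset[n]$. Let $\mu_j,u_j$ be the eigenvalues and orthonormal eigenvectors of $H^{(I)}$. Put $Y:=n^{-1/2}H_{I^c\times I}$ and $\ell_j:=Y^Tu_j$. The normalized Schur complement is
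\begin{equation}\label{eq:S}
S_I(z):=\frac{H_{I\times I}-z}{n}-\sum_j\frac{\ell_j\ell_j^T}{\mu_j-z}.
\end{equation}
If $\lambda_i,v_i$ are the eigenvalues and orthonormal eigenvectors of $H+nW$, where $W\in\Sym(I)$, and $w_i:=\sqrt n\,(v_i)_I$, then
\begin{equation}\label{eq:schur}
(S_I(z)+W)^{-1}=n\big[(H+nW-z)^{-1}\big]_{I\times I}=\sum_i\frac{w_iw_i^T}{\lambda_i-z}.
\end{equation}

Now let $|I|=k$. For a tuple $\Bi=(i_1,\dots,i_k)$ of distinct indices, write $\lambda_\Bi=(\lambda_{i_1},\dots,\lambda_{i_k})$ and
$$\omega_\Bi:=\binom nk n^{-k}\det(w_{i_1},\dots,w_{i_k})^2 .$$
When $W=0$, the average of $\omega_\Bi$ over all $I$ is $1$, by the Cauchy--Binet formula. For $E\in\R^k$ define
$$\Pi_E(\lambda):=\prod_{a=1}^k\frac{\eta^2}{(\lambda_a-E_a)^2+\eta^2},\qquad \cT(W):=\sum_\Bi\omega_\Bi\,\Pi_E(\lambda_\Bi).$$
Expanding the determinants gives
\begin{equation}\label{eq:minami}
\cT(W)=\binom nk\sum_{\sigma,\tau}\operatorname{sgn}(\sigma^{-1}\tau)\prod_{a=1}^k\eta\Im\big[(H+nW-E_a-\ii\eta)^{-1}\big]_{\sigma(a)\tau(a)},
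\end{equation}
where $\sigma,\tau$ run over the bijections from $[k]$ to $I$. So Step 1 applies to $\cT$. The use of such determinants to count tuples of eigenvalues goes back to Minami \cite{Mi}. Let $\cT^0(W)$ be the part of the sum defining $\cT(W)$ in which $|\lambda_{i_a}-E_a|\le\eta^{1/2}$ for all $a$.

\begin{theorem}[Step 2]\label{thm:step2}
Let $0<\eta\le n^{-4k}$ and $\max_{a,b}|E_a-E_b|\le5k$. The following hold with constants depending only on $k$.
\begin{enumerate}
\item Let $N-1$ be the number of eigenvalues of $H$ within distance $1$ of some $E_a$. For $1/n\le t\le1$ we have $(\cT-t)_+\le\cT^0$ and
$$\int_{\Sym(I)}(\cT(W)-t)_+\,dW\le C(N/t)^C\eta^k\big(\Delta(E)+\eta^{1/2}\big).$$
\item Let $e\in\R$ and $1/n\le h\le d/C\le1$. Suppose that $|E_a-e|\le h$ for all $a$, and that $H^{(I)}$ has no eigenvalue within distance $d$ of $e$. Put $B:=-S_I'(e)$. Then $\cT^0(W)=0$ unless $\|W+S_I(e)\|\le4h\|B\|$, and
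$$\int_{\Sym(I)}\cT^0(W)\,dW=(1+O(h/d))\,\Lambda\,(\pi\eta)^k\big(\Delta(E)+O(\eta^{1/2})\big),$$
where $0<\Lambda\le C(\det B)^{(k-1)/2}$ does not depend on $E$.
\end{enumerate}
\end{theorem}

Sections \ref{sec:structure} and \ref{sec:quadratic} contain the Littlewood--Offord estimates needed for Step 1. The two steps are proved in Sections \ref{sec:step1} and \ref{sec:step2}, and combined in Section \ref{sec:reg}. The corollaries are proved in Section \ref{sec:cor}. Two elementary lemmas are left to the appendices.

\section{Almost invariant subspaces have no arithmetic structure}\label{sec:structure}

Let $A:=X_n/\sqrt n$, and fix $K\ge4$ with $\P(\|A\|>K)\le e^{-n}$. Let $\xi'$ be an independent copy of $\xi$, and fix $K_0$ such that $\zeta:=(\xi-\xi')1_{|\xi-\xi'|\le K_0}$ is not identically zero. Define
$$\psi(t):=\E(1-\cos\zeta t),\qquad\psi(v):=\sum_i\psi(v_i).$$
For Bernoulli $\xi$, $\psi(v)$ is comparable to the squared distance from $v$ to $\pi\Z^n$. In general $\sqrt\psi$ is subadditive, $\psi(v)\le\|v\|^2$, and
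\begin{equation}\label{eq:psi}
|\E e^{\ii t\xi}|^2\le1-\psi(t)\quad(t\in\R),\qquad\psi(t)\ge ct^2\quad(|t|\le1/K_0).
\end{equation}

The next theorem treats at once all linear combinations of boundedly many eigenvectors and resolvent vectors $(A-z)^{-1}y$, at arbitrary energies.

\begin{theorem}\label{thm:structure}
For every $r$ there is $\delta>0$ such that the following holds. Let $\cY\subset\R^n$ be a fixed subspace of dimension at most $r$, supported on at most $\delta n$ coordinates. With probability at least $1-e^{-\delta n}$ we have
\begin{equation}\label{eq:structure}
\psi(v_{J^c})\ge\delta\min(\|v\|^2,n)
\end{equation}
for every $J\subset[n]$ with $|J|\le\delta n$, and every $v\in\R^n$ with $\|v\|\le e^{\delta n}$ that satisfies
\begin{equation}\label{eq:krylov}
q(A)v\in\sum_{j<\deg q}A^j\cY
\end{equation}
for some real monic polynomial $q$ of degree at most $r$ with all roots in $\{|z|\le K\}$.
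\end{theorem}

For a single approximate eigenvector, a result of this type is the core of \cite{CJMS1,CJMS2}. From those papers we take the passage to a lazy off-diagonal block and the idea of Lemma \ref{lemma:rank} below. Working at the first scale where structure appears is due to Rudelson and Vershynin \cite{RV}, and averaging over the vector follows Tikhomirov \cite{Ti}. We need two lemmas. The first is proved in Appendix \ref{app:sparse}.

\begin{lemma}\label{lemma:sparse}
For every $r$ there is $c>0$ such that, with probability at least $1-e^{-cn}$,
$$\Big\|\sum_{j=0}^rA^jx_j\Big\|\ge c\max_j\|x_j\|$$
for all $x_0,\dots,x_r\in\R^n$ supported on a common set of size at most $cn$.
\end{lemma}

Let $\zeta^*$ equal $\zeta$ with probability $1/4$ and $0$ otherwise. Its characteristic function is $1-\psi/4$, which dominates $|\E e^{\ii t\xi}|$.

\begin{lemma}\label{lemma:rank}
There are $c_2,c_3,\delta_1\in(0,1/2)$, depending only on $\xi$, with the following property. Let $d=\lfloor\delta_1n\rfloor$, let $Z$ be an $(n-d)\times d$ matrix of iid copies of $\zeta^*$, and let $j(Z)$ be the number of its singular values below $c_2\sqrt n$. For every matrix $U$ with $d$ rows and every $0\le j\le d$,
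$$\E\big[e^{-\|ZU\|_2^2/2}1_{j(Z)\ge j}\big]\le e^{-c_3jn}\big(C\,\E_ge^{-c_3\psi(Ug)}\big)^{n-d}.$$
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:rank})
Let $x$ be a row of $Z$ and $\chi$ its characteristic function, so that $0\le\chi\le e^{-\psi/4}$. Let $W$ be a $d\times j$ matrix with singular values in $[1/2,2]$, and let $a\in\R^d$. By the Hanson--Wright inequality,
$$\E_{g'}\chi(a+Wg')=\E_xe^{\ii\langle a,x\rangle}e^{-\|W^Tx\|^2/2}\le Ce^{-cj}.$$
If $\psi(a)\ge64j$, the same quantity is at most $2e^{-c\psi(a)}$. Indeed, by subadditivity $\psi(a+Wg')\ge\psi(a)/4$ unless $\|g'\|^2\ge\psi(a)/16\ge4j$. So in all cases it is at most $Ce^{-b(j+\psi(a))}$, with $0<b<1$ depending only on $\xi$. Taking $a=Ug$ we get
\begin{equation}\label{eq:row}
\E_xe^{-\|U^Tx\|^2/2-\|W^Tx\|^2/2}\le Ce^{-bj}\,\E_ge^{-b\psi(Ug)}.
\end{equation}

Put $c_2^2=b/16$. If $j(Z)\ge j$, there is a $d\times j$ matrix $W_0$ with orthonormal columns and $\|ZW_0\|_2^2\le c_2^2nj$. Round its entries independently and without bias to the grid $\tau d^{-1/2}\Z$. The result $W$ satisfies $\E\|W-W_0\|\le C\tau$ and $\E\|Z(W-W_0)\|_2^2\le K_0^2\tau^2nj$. Hence, for a small constant $\tau$, some grid matrix $W$ has singular values in $[1/2,2]$ and $\|ZW\|_2^2\le4c_2^2nj$. There are at most $(C/\tau)^{dj}$ grid matrices of norm at most $2$. Thus
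$$1_{j(Z)\ge j}\le e^{bnj/8}\sum_We^{-\|ZW\|_2^2/2},$$
where the sum, over grid matrices with singular values in $[1/2,2]$, has at most $e^{bnj/8}$ terms if $\delta_1$ is small. Apply \eqref{eq:row} to each row and take $c_3=b/4$.
\end{proof}

We now prove Theorem \ref{thm:structure}, working on the event that $\|A\|\le K$ and Lemma \ref{lemma:sparse} holds. We will choose a small constant $\alpha$, and then $\delta$ much smaller than $\alpha$. The constants $C,c$ in the proof depend on neither.

\subsection{Reduction to an orthonormal frame}
Let $v\ne0$ satisfy \eqref{eq:krylov}. Write $q(x)=x^l+a_1x^{l-1}+\dots+a_l$ and $q(A)v=\sum_{j=1}^lA^{l-j}y_j$ with $y_j\in\cY$. Set $v_0=v$ and $v_j=Av_{j-1}+a_jv-y_j$, so that $v_l=0$. The matrix $V_0=(v_0,\dots,v_{l-1})$ satisfies $AV_0=V_0D_0+(y_1,\dots,y_l)$, where $D_0$ is a companion matrix of $q$. Its column space $\cV$ therefore satisfies $A\cV\subset\cV+\cY$. Since $q(D_0)=0$, every vector of $\cV$ satisfies \eqref{eq:krylov}.

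Let $\delta_0$ be a small constant, let $w\in\cV$, and let $x$ have at most $\delta_0n$ nonzero coordinates. Then $q(A)(x-w)$ has the form treated in Lemma \ref{lemma:sparse}, with leading vector $x$. Hence
\begin{equation}\label{eq:incomp}
\|x\|+\|w\|\le C\|x-w\|.
\end{equation}
Let $V$ be an $n\times s$ matrix, $s\le r$, whose columns form an orthonormal basis of $\cV$. Taking $x\in\cY$ in \eqref{eq:incomp} shows that
\begin{equation}\label{eq:frame}
AV=VD+Y,\qquad\|D\|,\|Y\|\le C,
\end{equation}
where the columns of $Y$ lie in $\cY$.

Taking $x=w_J$ shows that $\|w_{J^c}\|\ge c\|w\|$ whenever $|J|\le\delta_0n$. All but $\delta_0n/2$ rows of $V$ have norm at most $C/\sqrt n$. By \eqref{eq:psi}, applied on these rows, \eqref{eq:structure} holds when $\|v\|\le c\sqrt n$. The Gram matrix of these rows is bounded below by a constant. By Chebyshev's inequality, so is the Gram matrix of a random set of $d=\lfloor\delta_1n\rfloor$ of them, with probability $1-o(1)$. Thus there are a small constant $c_1$ and a set $I$ of size $d$ with
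\begin{equation}\label{eq:small}
\psi(V_I\theta)\ge c_1\|\theta\|^2\qquad\text{for }\|\theta\|\le c_1\sqrt n .
\end{equation}

As $\psi(v_{J^c})\ge\psi(v)-|J|$, it remains to rule out the existence of $\theta$ with $c_1\sqrt n\le\|\theta\|\le e^{\delta n}$ and $\psi(V_I\theta)\le\alpha n$. Suppose that there is one, and let $\theta_0$ be a shortest one. Let $\theta_1\in\Z^s$ be nearest to $\theta_0$, and put
$$N:=\lfloor\|\theta_0\|\rfloor,\qquad\ep:=\frac{\sqrt{\alpha n}}{10N}.$$
For small $\alpha$ we have $e^{-\delta n}\le\ep\le\sqrt{c_1}/2$. Round $(D,Y)$ to a point of a fixed $\ep$-net, of size $\ep^{-C}$. By subadditivity, \eqref{eq:small} and \eqref{eq:frame}, every $U$ with $\|U-V\|_2\le\ep$ has the following properties.
\begin{itemize}
\item[(a)] $\psi(U_I\theta)\ge\frac14\min(c_1\|\theta\|^2,\alpha n)$ for all $\|\theta\|\le N$.
\item[(b)] $\psi(U_I\theta_1)\le4\alpha n$.
\item[(c)] $\|AU-UD-Y\|_2\le C\ep$.
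\end{itemize}

\subsection{The first moment}
There are at most $C^n$ choices of $(s,I,N,\theta_1,D,Y)$. Fix one. Let $\Gamma$ be the law of an $n\times s$ matrix with iid $N(0,1/n)$ entries. The ball $\|U-V\|_2\le\ep$ has $\Gamma$-measure at least $(c\ep)^{sn}$. By Markov's inequality, the probability that our choice occurs is at most
\begin{equation}\label{eq:first}
C^n\ep^{-sn}\int1_{\text{(a),(b)}}\,\P(\text{(c) holds for }U)\,d\Gamma(U).
\end{equation}

Fix $U$. For a deterministic matrix $B$, the probability in \eqref{eq:first} is at most
$$C^n\,\E e^{-\|X_nU-B\|_2^2/2\ep^2}\le C^n\,\E_g\big|\E_{X_n}e^{\ii\langle g,X_nU\rangle/\ep}\big|.$$
The inner expectation is a product over the entries of $X_n$. Keep only the factors from $I^c\times I$, and bound each by the characteristic function of $\zeta^*$. Integrating in $g$ again gives the bound
$$C^n\,\E_Z\exp\Big(-\frac{\|ZU_I\|_2^2+\|Z^TU_{I^c}\|_2^2}{2\ep^2}\Big).$$
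Conditions (a) and (b) involve only $U_I$, and the integral over $U_{I^c}$ is explicit:
$$\int e^{-\|Z^TU_{I^c}\|_2^2/2\ep^2}d\Gamma=\det\Big(1+\frac{Z^TZ}{n\ep^2}\Big)^{-s/2}\le C^n\ep^{s(d-j(Z))}.$$
Next, (a) applies to $\theta=g/\ep$ unless $\|g\|>\sqrt{\alpha n}/10$. So, for $\delta$ small in terms of $\alpha$,
$$\E_ge^{-c_3\psi(U_Ig/\ep)}\le C\ep^s+Ce^{-c\alpha n}\le C\ep^s .$$
By Lemma \ref{lemma:rank}, the expression \eqref{eq:first} is therefore at most
$$C^n\,\Gamma(\text{(b) holds})\sum_{j\ge0}\ep^{-sj}e^{-c_3jn}\le C^n\,\Gamma(\text{(b) holds}).$$

Under $\Gamma$, the coordinates of $U_I\theta_1$ are iid Gaussians of standard deviation at least $c_1/2$. Such a variable $y$ satisfies $\P(\psi(y)\le t)\le C\sqrt t$. To see this, condition $\zeta$ on $|\zeta|\ge c$. If $\psi(y)\le t$, then $1-\cos\zeta y\le Ct$ with probability at least $1/2$ in $\zeta$. For each fixed $\zeta$, this has probability $O(\sqrt t)$ in $y$, and Fubini's theorem gives the claim.

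Condition (b) forces $d/2$ of the coordinates to satisfy $\psi(y)\le C\alpha$. So it has measure at most $(C\alpha)^{d/4}$. The total probability of failure is at most $C^n\alpha^{d/4}$, which is less than $e^{-n}$ for small $\alpha$. This proves Theorem \ref{thm:structure}.

\section{Quadratic forms under linear constraints}\label{sec:quadratic}

In \eqref{eq:S}, the poles close to $z$ contribute through a few linear forms $\ell_j$, and the other poles contribute a quadratic form. The next lemma shows that the quadratic form remains smooth when the linear forms are prescribed to exponential accuracy. Its proof uses the decoupling method of Costello, Tao and Vu \cite{CTV}, on the Fourier side as in \cite{Ng,CJMS2}.

\begin{lemma}\label{lemma:quadratic}
Fix $k,m,M,r$. There are $C,c>0$ such that $H$ has the following property with probability at least $1-e^{-cn}$.

Let $u_1,\dots,u_n$ be any orthonormal eigenbasis of $H$, in any order, with eigenvalues $\mu_j$. Let $Y$ be an independent $n\times k$ matrix of iid copies of $\xi$, and put $\ell_j=Y^Tu_j$ and $\ell=(\ell_1,\dots,\ell_m)$. Let $\Phi$ be a symmetric $k\times k$ matrix of real rational functions vanishing at infinity, with a common denominator of degree at most $r$ whose roots are non-real and of modulus at most $3n$. Suppose that $\|\Phi(\mu_j)\|\le e^{cn}$ for all $j>m$, and that $\|\Phi(\mu_j)\|\ge\sigma\ge0$ for $M$ of these $j$. Then, for all $\ell^0\in\R^{mk}$ and $e^{-cn}\le\beta\le1$,
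$$\Big|\E_Y\exp\Big(-\frac{\|\ell-\ell^0\|^2}{2\beta^2}+\ii\sum_{j>m}\ell_j^T\Phi(\mu_j)\ell_j\Big)\Big|\le\frac{C\beta^{mk}}{(1+\sigma)^{M/2}}+e^{-cn}.$$
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:quadratic})
Take $\delta$ from Theorem \ref{thm:structure} with parameter $k+m+M+r$. Let $J$ contain each index independently with probability $\delta/2$. Let $Y'$ be obtained from $Y$ by resampling the rows in $J$, and let $y=Y-Y'$ have columns $y_1,\dots,y_k$. By Fubini's theorem and Markov's inequality, we may assume the following about $H$:
\begin{itemize}
\item $\|A\|\le K$, and the conclusion of Theorem \ref{thm:structure} holds for $\cY=0$;
\item with probability $1-e^{-cn}$ in $(J,y)$, it also holds for $\cY=\operatorname{span}(y_1,\dots,y_k)$, and $|J|\le\delta n$, $\|y\|_2\le n$.
\end{itemize}

Let $F(Y)$ be the exponential in the statement. By the Cauchy--Schwarz inequality, $|\E F(Y)|^2\le\E F(Y)\overline{F(Y')}$. The product of the two Gaussian factors equals
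$$e^{-\|\ell(y)\|^2/4\beta^2}\ \E_g\exp\Big(\frac{\ii}{\sqrt2\beta}\langle g,\ell(Y)+\ell(Y')-2\ell^0\rangle\Big).$$
After this substitution, the total phase is an affine function of $Y_{J^c}$. The coefficient of the $a$-th column is the restriction to $J^c$ of
$$v_a=\frac{\sqrt2}\beta\sum_{j\le m}g_{ja}u_j+2\sum_bP\,\Phi_{ab}(H)y_b,$$
where $P$ is the projection onto the span of the $u_j$, $j>m$. This vector satisfies \eqref{eq:krylov}: take for the roots of $q$ the roots of the denominator of $\Phi$ and $\mu_1,\dots,\mu_m$, all divided by $n$. Also $\|v_a\|\le e^{\delta n}$ if $c$ is small and $\|g\|_2,\|y\|_2\le n$.

We average over $Y_{J^c}$ using \eqref{eq:psi} and \eqref{eq:structure}, and then over $g$. The two parts of $v_a$ are orthogonal, so
\begin{equation}\label{eq:decoupled}
|\E F|^2\le C\beta^{mk}\,\E_y\exp\Big(-\frac{\|\ell(y)\|^2}{4\beta^2}-2\delta\sum_{j>m}\|\Phi(\mu_j)y^Tu_j\|^2\Big)+e^{-cn}.
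\end{equation}

Keep only the $M$ indices from the hypothesis in the sum. Let $L$ be the vector formed by the $y^Tu_j$ for these indices and for $j\le m$. By \eqref{eq:psi}, a row of $y$ has characteristic function at most $\exp(-\frac\delta{2k}\sum_a\psi(t_a))$ at $t\in\R^k$. Theorem \ref{thm:structure} with $\cY=0$ then gives
$$|\E e^{\ii\langle\theta,L\rangle}|\le e^{-c\min(\|\theta\|^2,n)}\qquad\text{for }\|\theta\|\le e^{\delta n}.$$
Hence, for any matrix $T$ of bounded size with $\|T\|\le e^{\delta n/2}$,
$$\E e^{-\|TL\|^2/2}=\E\,e^{\ii\langle T^Tg,L\rangle}\le\det(1+cTT^T)^{-1/2}+e^{-cn}.$$
In \eqref{eq:decoupled}, $T$ has $mk$ singular values of order $1/\beta$, and $M$ further ones of size at least $c\sigma$. So the expectation there is at most $C\beta^{mk}(1+\sigma)^{-M}+e^{-cn}$, and the lemma follows after decreasing $c$.
\end{proof}

We deduce a crude bound on clusters of eigenvalues, by an argument in the style of \cite{ESY}. By Theorem \ref{thm:structure}, with probability $1-e^{-cn}$ every unit eigenvector of $H$ has at least $cn$ coordinates of size at least $c/\sqrt n$. On this event, the imaginary part of \eqref{eq:schur} shows that for all $e\in\R$ and $t>0$,
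\begin{equation}\label{eq:manyrows}
\min_j|\lambda_j-e|\le t\ \Longrightarrow\ |S_{\{i\}}(e+\ii t)|\le Ct\ \text{ for at least $cn$ indices $i$}.
\end{equation}

\begin{lemma}\label{lemma:crowd}
Fix $m\ge1$. For $e\in\R$ and $t>0$, the probability that $H$ has more than $m$ eigenvalues in $[e-t,e+t]$ is at most $Ct^m+e^{-cn}$.
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:crowd})
We may assume $e^{-cn}\le t\le1$. On this event each $H^{(\{i\})}$ has $m$ eigenvalues $\mu_1,\dots,\mu_m$ in the interval, by interlacing. By \eqref{eq:S}, $|S_{\{i\}}(e+\ii t)|\ge\sum_{j\le m}\ell_j^2/2t$. So \eqref{eq:manyrows} gives $cn$ indices $i$ for which $\sum_{j\le m}\ell_j^2\le Ct^2$. For a given $i$ this has probability at most $Ct^m+Ce^{-cn}$, by Lemma \ref{lemma:quadratic} with $\Phi=0$. Now apply Markov's inequality to the number of such $i$.
\end{proof}

\section{Proof of Theorem \ref{thm:step1}}\label{sec:step1}

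We use the following consequence of the local semicircle law.

\begin{lemma}\label{lemma:local}
{\rm(\cite[Theorem 3.1]{ESY}; for symmetric matrices see \cite[Theorem 1.11]{Er}.)} If $J\subset\cB_\kappa$ is an interval with $C\le|J|\le cn$, then with probability at least $1-Ce^{-c\sqrt{|J|}}$ the number of eigenvalues of $H$ in $J$ lies between $c|J|$ and $C|J|$.
\end{lemma}

A dyadic decomposition shows that, for each fixed $l$ and uniformly in $e\in\cB_\kappa$,
\begin{equation}\label{eq:moments}
\E\Big(\sum_j(1+|\lambda_j-e|)^{-2}\Big)^l=O(1).
\end{equation}
If $|J|$ is of order $n$, then $J$ contains an eigenvalue with probability $1-e^{-cn}$. This follows from the bounded differences inequality, since changing one row and column changes the number of eigenvalues in $J$ by $O(1)$.

Let $Z$ consist of the points of $Z_1,\dots,Z_p$ and their conjugates. Let $\cR$ be the space of real rational functions that vanish at infinity and have only simple poles, all in $Z$. Its dimension is at most $4k$. The points of $Z$ may be extremely close to each other, so we use the norm
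$$\|\phi\|_*:=\sup\{|\phi(x)|:x\in\CC,\ \dist(x,Z)\ge1\}.$$
The following lemma is proved in Appendix \ref{app:rational}.

\begin{lemma}\label{lemma:rational}
Let $\phi\in\cR$.
\begin{enumerate}
\item If $D=\dist(x,Z)$, then $|\phi(x)|\le C_k(D^{-1}+D^{-4k})\|\phi\|_*$.
\item Let $\Sigma\subset\R$. Suppose that within distance $R$ of each point of $Z$ there are $M+4k$ points of $\Sigma$ at mutual distances at least $2$. Then $|\phi(x)|\ge(R+2)^{-8k}\|\phi\|_*$ for at least $M$ points $x\in\Sigma$.
\end{enumerate}
\end{lemma}

\subsection{Conditioning on the minor}
Let $I=\bigcup_bI_b$, and use the notation of \eqref{eq:S}. Order the eigenvalues $\mu_j$ of $H^{(I)}$ by increasing distance $d_j$ from $\Re Z$. We fix integers $M_0$ and $M$, large in terms of $k$ and in this order, and then a much larger integer $m_0$. Put $m=2km_0$. In this section $a$ denotes an exponent which may change from line to line, but which depends only on $k,M_0,M$ and not on $m_0$.

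Let $\Theta\ge2$ be the least integer such that
\begin{itemize}
\item $d_{m+1}\ge1/\Theta$ and $\sum_j(1+d_j)^{-2}\le\Theta$;
\item within distance $\Theta$ of each point of $Z$ there are $m+M+4k$ eigenvalues $\mu_j$ at mutual distances at least $2$.
\end{itemize}
(If there is none, put $\Theta=\infty$.) If $d_{m+1}<1/t$, then some point of $\Re Z$ has more than $m_0$ eigenvalues within distance $1/t$. Hence Lemmas \ref{lemma:crowd} and \ref{lemma:local}, with the remarks after the latter, give $\P(\Theta>t)\le Ct^{-m_0}+e^{-cn}$ for all $t\ge1$.

Put $\beta=e^{-c'n}$, where $c'>0$ is sufficiently small. Call $H^{(I)}$ {\it good} if $\Theta\le1/\beta$ and it has the property in Lemma \ref{lemma:quadratic}. Then
\begin{equation}\label{eq:Theta}
\P(H^{(I)}\text{ is not good})\le\beta,\qquad\E\,\Theta^{m_0-1}1_{\rm good}\le C.
\end{equation}
If $H^{(I)}$ is not good we set $f=0$. From now on we condition on a good $H^{(I)}$ and on $H_{I\times I}$.

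\subsection{A smooth density}
Give $\cR$ a Euclidean norm equivalent to $\|\cdot\|_*$ up to a factor depending only on $k$. Let $\cQ$ be the Euclidean space of linear maps from $\cR$ to $\Sym(I)$. Define $\ell=(\ell_1,\dots,\ell_m)$, and define $q\in\cQ$ by
$$q[\phi]:=\sum_{j>m}\phi(\mu_j)\ell_j\ell_j^T .$$
Extend $q$ to complex $\phi$ by linearity. For $z\in Z$, the function $\phi_z(x)=(x-z)^{-1}$ has norm at most $1$, and
\begin{equation}\label{eq:data}
S_I(z)=\frac{H_{I\times I}-z}n-\sum_{j\le m}\frac{\ell_j\ell_j^T}{\mu_j-z}-q[\phi_z].
\end{equation}

A linear functional on $\cQ$ is a symmetric matrix $\Phi$ with entries in $\cR$, and its value at $q$ is $\sum_{j>m}\ell_j^T\Phi(\mu_j)\ell_j$. Write $|\Phi|$ for its Euclidean norm. By Lemma \ref{lemma:rational},
\begin{equation}\label{eq:HS}
\sum_{j>m}\|\Phi(\mu_j)\|^2\le C\Theta^a|\Phi|^2,
\end{equation}
and $\|\Phi(\mu_j)\|\ge c\Theta^{-a}|\Phi|$ for at least $M$ indices $j>m$.

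Let $D:=(\ell,q)+\beta g$, and let $p_D$ be its density. By Lemma \ref{lemma:quadratic}, the Fourier transform of $p_D$ in the variable $q$ is at most
$$C(1+\Theta^{-a}|\Phi|)^{-M/2}+\beta^{-mk}e^{-cn}\qquad\text{for }|\Phi|\le\beta^{-2},$$
uniformly in the variable $\ell$. For larger $\Phi$ it is at most $\beta^{-mk}e^{-\beta^2|\Phi|^2/2}$. As $M$ is large and $c'$ is small, Fourier inversion gives
\begin{equation}\label{eq:smooth}
\sup|\partial_q^\alpha p_D|\le C\Theta^a\qquad\text{for }|\alpha|\le M_0.
\end{equation}

\subsection{Resampling}
For $\phi\in\cR$, let $r_b(\phi)$ be the sum of the residues of $\phi$ at the points of $Z_b\cup\overline{Z_b}$. Integrating around the $s/3$-neighborhood of this set and using Lemma \ref{lemma:rational}, we get $|r_b(\phi)|\le Cs^{-4k}\|\phi\|_*$. Define $T:\cW\to\cQ$ by
$$(TW)[\phi]:=-\sum_br_b(\phi)W_b.$$
Then $T$ is injective and $\|T\|\le Cs^{-4k}$. Replacing $q$ by $q+TW$ in \eqref{eq:data} replaces $S_I(z)$ by $S_I(z)+W_b$ for each $z\in Z_b$.

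Write $D=(D',w)$, where $w$ is the orthogonal projection onto $T\cW$. Let $p'$ be the density of $D'$, and let $f_0$ be the conditional density of $w$ given $D'$. Define
$$f(W):=|\det T|\,f_0(w+TW),$$
where $T$ is viewed as a map onto its image. Then $f$ is a probability density. Resampling $w$ given $D'$ preserves the law of $D$. So for every bounded measurable $F$,
\begin{equation}\label{eq:resample}
\E F(D)=\E\int f(W)F(D+TW)\,dW.
\end{equation}

We next bound $f$. Compare $f_0$ with its Taylor polynomial on a ball of radius $1/L$, $L\ge1$, and use $\int f_0=1$. This gives
$$\|f_0\|_{C^1}\le C\big(L^{\dim\cW+1}+L^{1-M_0}\|f_0\|_{C^{M_0}}\big).$$
Choose $L^{M_0}=1+\|f_0\|_{C^{M_0}}$, where $M_0\ge4(k^2+1)$. By \eqref{eq:smooth},
$$\|f_0\|_{C^1}^2\le C\big(1+\Theta^a/p'(D')\big)^{1/2}.$$
Write $D'=(\ell',q')$, and let $\chi(D')=(1+\|\ell'\|)^{mk+1}(1+\|q'-\E q'\|)^{\dim\cQ+1}$. The moments of $\ell'$ are bounded by constants, and those of $q'-\E q'$ are controlled by \eqref{eq:HS} and the Hanson--Wright inequality. Therefore
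$$\E\,p'(D')^{-1/2}=\int(p')^{1/2}\le(\E\chi(D'))^{1/2}\Big(\int\chi^{-1}\Big)^{1/2}\le C\Theta^a.$$
So the conditional expectation of $\|f\|_{C^1}^2$ is at most $Cs^{-C}\Theta^a$. Taking $m_0>a+1$ in \eqref{eq:Theta}, we get $\E\|f\|_{C^1}^2\le Cs^{-C}$.

Finally, let $c_0=c'/2$. We may assume that $\eta^{-2}e^{-c_0n}\le2$, as otherwise there is nothing to prove. For any value of $(\ell,q)$, define matrices $S(z)$ by \eqref{eq:data}. Let $F(\ell,q)$ be the value of $\Psi$ on the blocks $\eta n^{-1}[S(z)^{-1}]_{I_b\times I_b}$, $z\in Z_b$, or zero if an inverse does not exist. By \eqref{eq:schur}, for the true data,
$$F(\ell,q+TW)=\Psi(G(W)),\qquad\|(S_I(z)+W_b)^{-1}\|\le n/\eta.$$
With probability $1-e^{-n}$ we have $\|g\|,\|\ell\|\le n$, and then the noise $\beta g$ changes each $S(z)$ by $O(n^2\beta/\eta)$. Hence $F(D+TW)=\Psi(G(W))+O(n^3\beta/\eta^2)$, uniformly in $W$. Together with \eqref{eq:resample} and \eqref{eq:Theta}, this proves Theorem \ref{thm:step1}.

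\section{Proof of Theorem \ref{thm:step2}}\label{sec:step2}

We start with a matrix version of spectral averaging.

\begin{lemma}\label{lemma:average}
If $H$ has simple spectrum, then for every measurable $F\ge0$,
$$\int_{\Sym(I)}\sum_\Bi\omega_\Bi^{(k+1)/2}F(\lambda_\Bi)\,dW\le C_k\int_{\R^k}F(\lambda)\Delta(\lambda)\,d\lambda.$$
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:average})
The discriminant of $H+nW$ is a nonzero polynomial in $W$, so the spectrum is simple for almost every $W$. Let $\mathcal M$ be the set of $(W,v_1,\dots,v_k)$ such that $H+nW$ has simple spectrum, the $v_a$ are orthonormal eigenvectors, and $w=(w_1,\dots,w_k)$ is invertible. It is a manifold on which $W$ gives local coordinates. Differentiating $(H+nW)v_a=\lambda_av_a$ gives
$$w_b^T\,dW\,w_a=\delta_{ab}\,d\lambda_a+(\lambda_a-\lambda_b)\,v_b^Tdv_a .$$
The map $W\mapsto w^TWw$ has determinant $(\det w)^{k+1}$. So on $\mathcal M$,
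$$|\det w|^{k+1}|dW|=\Delta(\lambda)\,|d\lambda\wedge\Omega|,\qquad\Omega:=\bigwedge_{a<b}v_b^Tdv_a.$$
In particular $\lambda$ is a submersion. It suffices to bound the integral of $|\Omega|$ over almost every fiber of $\lambda$ by a constant.

Fix $\lambda$ such that no $\lambda_a$ is an eigenvalue of $H^{(I)}$. Then each space $\mathcal K_a=\{v:((H-\lambda_a)v)_{I^c}=0\}$ has dimension $k$. Let $\mathcal O\subset\prod_a\mathcal K_a\cong\R^{k^2}$ be the algebraic set defined by $v_a^Tv_b=\delta_{ab}$. At a point of $\mathcal O$ with $w$ invertible, the equations $(H+nW)v_a=\lambda_av_a$ determine a unique matrix $W$ supported on $I\times I$. It is symmetric, because $w_b^TWw_a=\lambda_a\delta_{ab}-v_b^THv_a$.

Thus the fiber is a relatively open subset of $\mathcal O$, and is a submanifold of dimension $\binom k2$ in a ball of radius $\sqrt k$. On it, $|\Omega|$ is at most the Euclidean volume element, by Hadamard's inequality. Almost every affine subspace of complementary dimension meets the fiber transversally. The intersection points are then isolated points of a real algebraic set defined by equations of degree at most two. By Milnor's bound \cite{Mil} there are at most $3^{k^2}$ of them. The Cauchy--Crofton formula now bounds the volume of the fiber by $C_k$.
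\end{proof}

\subsection{Proof of (1)}
We have $\cT-\cT^0\le n^{2k}\eta\le t/2$. So $(\cT-t)_+\le\cT^0$, and $\cT>t$ implies $\cT^0>t/2$. Since $W$ has rank at most $k$, the sum $\cT^0$ has at most $(N+2k)^k$ terms. With $l=(k+1)/2$, H\"older's inequality gives
$$(\cT-t)_+\le(2/t)^{l-1}(\cT^0)^l\le C(N/t)^C\sum_\Bi\omega_\Bi^l\,\Pi_E(\lambda_\Bi)1_{\|\lambda_\Bi-E\|_\infty\le\eta^{1/2}}.$$
Moreover,
\begin{equation}\label{eq:poisson}
\int_{\|\lambda-E\|_\infty\le\eta^{1/2}}\Pi_E(\lambda)\Delta(\lambda)\,d\lambda=(\pi\eta)^k\big(\Delta(E)+O(\eta^{1/2})\big).
\end{equation}
So Lemma \ref{lemma:average} proves the claim when $H$ has simple spectrum. By \eqref{eq:minami}, $\cT$ is continuous in $H$, and the general case follows by approximation and Fatou's lemma.

\subsection{Proof of (2)}
We have $B=n^{-1}+\sum_j\ell_j\ell_j^T/(\mu_j-e)^2$, which is positive definite. Put $U:=B^{-1/2}(W+S_I(e))B^{-1/2}$. Expanding each term of \eqref{eq:S} at $e$, we get for complex $z$ with $|z-e|\le6h$
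\begin{equation}\label{eq:linear}
B^{-1/2}(S_I(z)+W)B^{-1/2}=U-(z-e)+O(h^2/d),
\end{equation}
where the error does not depend on $U$.

For real $x$ in this range, the number of eigenvalues of $H+nW$ below $x$ is a constant plus the number of negative eigenvalues of $S_I(x)+W$. If $\cT^0(W)\ne0$, there are $k$ eigenvalues in $[e-2h,e+2h]$. Taking $x=e\pm3h$ in \eqref{eq:linear} then gives $\|U\|\le4h$, which is the claim about the support. Conversely, if $\|U\|\le5h$ there are exactly $k$ eigenvalues, say $\lambda_1,\dots,\lambda_k$, in $(e-6h,e+6h)$.

For complex symmetric $U$ with $\|U\|\le5h$, and $j=0,1$, define
$$P_j(U):=-\frac1{2\pi\ii}\oint_{|z-e|=6h}(z-e)^jB^{1/2}(S_I(z)+W)^{-1}B^{1/2}\,dz .$$
These are holomorphic in $U$, and $P_j=U^j+O(h^{j+1}/d)$ by \eqref{eq:linear}. Hence
$$M(U):=P_0^{-1/2}P_1P_0^{-1/2}=U+O(h^2/d).$$
By Cauchy's estimates, the derivative of $M$ is the identity plus $O(h/d)$ on $\|U\|\le4h$. So $M$ is injective on the real ball $\|U\|\le4h$, has Jacobian $1+O(h/d)$, and its image contains the real ball of radius $3h$.

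For real $U$, let $\tilde w=B^{1/2}(w_1,\dots,w_k)$. By \eqref{eq:schur}, $P_0=\tilde w\tilde w^T$ and $P_1=\tilde w\operatorname{diag}(\lambda_a-e)\tilde w^T$. Since $P_0^{-1/2}\tilde w$ is orthogonal, the eigenvalues of $M(U)$ are exactly the $\lambda_a-e$. Also
$$\det(w_1,\dots,w_k)^2=\frac{\det P_0}{\det B}=\frac{1+O(h/d)}{\det B},\qquad dW=(\det B)^{(k+1)/2}dU.$$
Change variables from $W$ to $M$. Under Lebesgue measure on symmetric matrices, the eigenvalues of $M$ have density proportional to $\Delta$. So \eqref{eq:poisson} gives (2), with $\Lambda=C_k\binom nkn^{-k}(\det B)^{(k-1)/2}$.

\section{Proof of Theorem \ref{thm:reg}}\label{sec:reg}

Take $c_0$ from Theorem \ref{thm:step1} with $\kappa/2$ in place of $\kappa$, and put $\eta=e^{-c_0n/(k+4)}$. For a box $Q$, let $Q^+$ and $Q^-$ be obtained by moving all faces outwards and inwards by $\eta^{1/2}$.

Suppose that $[k]$ is partitioned into $p$ groups, of sizes $k_1,\dots,k_p$. For $E\in\R^k$, let $E^b$ be the part of $E$ in the $b$-th group, and put $\Delta_*(E):=\prod_b\Delta(E^b)$. Let $I_b$ be independent uniformly random subsets of $[n]$ of sizes $k_b$, and let $\cT_b$ be the function $\cT$ for $I_b$ and $E^b$. For $0\le t\le1$ define
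$$L_t(E):=(\pi\eta)^{-k}\,\E\prod_b(\cT_b(0)-t)_+ .$$

\subsection{Comparison with $\rho_k$}
By the Cauchy--Binet formula and Jensen's inequality,
$$\E_{I_b}(\cT_b(0)-t)_+\ge\Big(\sum_\Bi\Pi_{E^b}(\lambda_\Bi)-t\Big)_+\ge\sum_\Bi\big(\Pi_{E^b}(\lambda_\Bi)-t\big)_+ .$$
Let $t\ge1/n$. As a function of $E^b$, each term on the right is supported within $\eta^{1/2}$ of $\lambda_\Bi$. Its integral is $(1-O(t^{1/3}))(\pi\eta)^{k_b}$, because $\min(\Pi,t)\le t^{1/3}\Pi^{2/3}$. So for a small constant $t_0$,
\begin{equation}\label{eq:above}
\rho_k(Q)\le(1+Ct^{1/3})\int_{Q^+}L_t(E)\,dE\qquad(1/n\le t\le t_0).
\end{equation}
For $t=0$ the two inequalities in the first display are equalities. If sides of $Q$ from different groups are disjoint, then indices from different groups are automatically distinct for tuples in $Q$. In that case
\begin{equation}\label{eq:below}
\int_{Q^-}L_0(E)\,dE\le\rho_k(Q)+Cn^k\eta^{1/2}.
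\end{equation}

Now let $E,E'\in\cB_{\kappa/2}^k$. Let $Z_b$ consist of the points $E_a+\ii\eta$ and $E_a'+\ii\eta$ with $a$ in the $b$-th group, and suppose that these sets are $s$-separated. By \eqref{eq:minami}, $\prod_b(\cT_b(W_b)-t)_+$ is a function of $G(W)$, whose entries are bounded by $1$. We may take this function to be bounded and Lipschitz with constants $n^C$. Theorem \ref{thm:step1}, applied for each choice of the $I_b$, gives
\begin{equation}\label{eq:corner}
L_t(E)=(\pi\eta)^{-k}\,\E\int f(W)\prod_b(\cT_b(W_b)-t)_+\,dW+O(\eta).
\end{equation}
The same $f$ serves for $E$ and $E'$, and for all $t$.

\subsection{Proof of \eqref{eq:upper}}
Join $a$ and $a'$ if the centers of the corresponding sides of $Q$ are within distance $3$, and let the groups be the connected components. For $E=E'\in Q^+$ we can take $s=1$, and $\Delta_*(E)\le C\mm(E)$. In \eqref{eq:corner}, bound $f$ by its supremum and apply Theorem \ref{thm:step2}(1) to each factor. The numbers $N$ have bounded moments by \eqref{eq:moments}, so
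$$L_{t_0}(E)\le C(\mm(E)+\eta^{1/2}).$$
Now \eqref{eq:above} gives \eqref{eq:upper}.

\subsection{Proof of \eqref{eq:holder}}
Denote the given cube by $Q_0$, its center by $x$, and its side by $h_0$. By \eqref{eq:upper}, we may assume that $h_0$ is less than a small constant. Let $K_1$ be a large constant, and put $s_j=h_0^{K_1^{j-k^2}}$ for $0\le j\le k^2$. For some $j<k^2$, none of the distances $|x_a-x_{a'}|$ lies in $(s_{j+1},s_j]$. The relation $|x_a-x_{a'}|\le s_{j+1}$ is then an equivalence relation, and we let the groups be its classes.

Put $s=s_j/2$ and $h=3s_{j+1}=3(2s)^{K_1}$, and let $e_b$ be one of the $x_a$ in the $b$-th group. For points of $Q_0^+$, the coordinates in the $b$-th group are within $h$ of $e_b$, and different groups are $s$-separated. Moreover, there is a number $\sigma\in[s^{k^2},1]$ such that
\begin{equation}\label{eq:mDelta}
\mm(E)=(1+O(h/s))\,\sigma\Delta_*(E)\qquad\text{on }Q_0^+.
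\end{equation}

Let $d$ and $t$ be small powers of $h$, to be chosen below. Let $\mathcal G$ be the event that, for every $b$, $H^{(I_b)}$ has no eigenvalue within distance $d$ of $e_b$, and $\|S_{I_b}'(e_b)\|\le d^{-3}$. The first requirement fails with probability $O(d)$, by \eqref{eq:upper} with $k=1$. The expectation of $\|S'_{I_b}(e_b)\|$ over the event where it holds is $O(d^{-2})$, by \eqref{eq:moments}. Hence $\P(\mathcal G^c)=O(d)$.

Fix $E,E'\in Q_0^+$. By Theorem \ref{thm:step2}(1) and H\"older's inequality, the contribution of $\mathcal G^c$ to \eqref{eq:corner} is at most
$$Cs^{-C}t^{-C}d^{1/4}\big(\Delta_*(E)+\eta^{1/2}\big).$$
On $\mathcal G$ we use $(\cT_b-t)_+\le\cT_b^0\le\cT_b$ and Theorem \ref{thm:step2}(2). On the support of $\prod_b\cT_b^0$, the function $f$ differs by $O(hd^{-3}\|f\|_{C^1})$ from its value at $W^0=(-S_{I_b}(e_b))_b$. Also $\prod_b\Lambda_b\le Cd^{-C}$. Therefore, with $\Xi:=\E\big[1_{\mathcal G}f(W^0)\prod_b\Lambda_b\big]$,
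\begin{align*}
L_t(E)&\le(\Xi+\ep)\Delta_*(E)+\eta^{1/3},\\
L_0(E')&\ge(\Xi-\ep)\Delta_*(E')-\eta^{1/3}.
\end{align*}
Here $\ep=Cs^{-C_1}(t^{-C_1}d^{1/4}+hd^{-C_1})$, with $C_1\ge1$ independent of $K_1$. Choose $d=h^{1/(2C_1)}$ and $t=d^{1/(8C_1)}$, so that $\ep\le Cs^{-C_1}d^{1/8}$. Eliminating $\Xi$, we get
$$L_t(E)\Delta_*(E')\le L_0(E')\Delta_*(E)+2\ep\Delta_*(E)\Delta_*(E')+C\eta^{1/3}.$$
Integrate over $E\in Q^+$ and $E'\in(Q')^-$, and use \eqref{eq:above}, \eqref{eq:below} and \eqref{eq:upper}. This gives
$$\rho_k(Q)\Delta_*(Q')-\rho_k(Q')\Delta_*(Q)\le C(\ep+t^{1/3})\Delta_*(Q)\Delta_*(Q')+\eta^{1/4}.$$
The same holds with $Q$ and $Q'$ exchanged. By \eqref{eq:mDelta}, we obtain \eqref{eq:holder} with the factor $Cs^{-k^2}(\ep+t^{1/3}+h/s)$ in front of $\mm(Q)\mm(Q')$. If $K_1$ is large, this factor is $O(s)$. Since $s\le h_0^{K_1^{-k^2}}$, the proof is complete.

\section{Proof of Corollaries \ref{cor:lsv} and \ref{cor:gap}}\label{sec:cor}

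\subsection{The least singular value}
Let $N$ be the number of eigenvalues of $H$ in $[-\ep,\ep]$. Then $\sigma_n(X_n)\le\ep n^{-1/2}$ if and only if $N\ge1$. Recall that $\varrho(0)=1/\pi$. For $e^{-cn}\le\ep\le1$, Theorem \ref{thm:main} and \eqref{eq:R2} give $\E N=(1+o(1))2\ep/\pi$ and $\E N(N-1)=O(\ep^3)$. Hence
$$\P(N\ge1)=(1+o(1)+O(\ep^2))F_1(\ep).$$
For fixed $\ep$, all factorial moments of $N$ converge. The Bonferroni inequalities and the bound $R_k\le(Ck)^{k/2}$ then give $\P(N\ge1)\to F_1(\ep)$. The convergence is uniform in $\ep$, since $F_1$ is a continuous distribution function. These two estimates prove Corollary \ref{cor:lsv} for $\ep\ge e^{-cn}$. Smaller $\ep$ are covered by monotonicity.

\subsection{Small gaps in the bulk}
Let $A$ be a finite union of bounded rectangles in $[-2+\kappa,2-\kappa]\times[0,\infty)$, and put
$$\mathcal A:=\{(y,y'):(y/n,\sqrt n(y'-y))\in A\}.$$
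Let $N_A$ be the number of pairs $i<j$ with $(\lambda_i,\lambda_j)\in\mathcal A$. We show that the $l$-th factorial moment of $N_A$ tends to $\nu(A)^l$.

A family of $l$ distinct pairs forms a graph. When we count such families using \eqref{eq:upper}, a component with $j$ vertices contributes a factor $O(n\cdot n^{-(j-1)/2}\cdot n^{-j(j-1)/4})$. This is $O(1)$ for $j=2$ and $O(n^{-3/2})$ for $j\ge3$. So the factorial moment equals $\rho_{2l}(\mathcal A^l)+o(1)$. For the same reason, with probability $1-o(1)$ all pairs counted by $N_A$ are consecutive.

Fix a small $h$, and cut $\R$ into intervals $J$ of length $h$. Let $nu_J$ be the center of $J$, and let $N_J$ be the number of eigenvalues in $J$. Put $a(u):=\int x1_A(u,x)\,dx$, a step function. For all but $O(1)$ intervals,
$$\mm(\mathcal A\cap J^2)=(1+o(1))\frac hn\,a(u_J),\qquad\mm(J^2)=\frac{h^3}3 .$$
By \eqref{eq:upper}, we change $\rho_{2l}(\mathcal A^l)$ by $o(1)$ if we keep only the parts in the cubes $J_1^2\times\dots\times J_l^2$, where the $J_i$ are non-exceptional and at mutual distances at least $1$. In each such cube, approximate $\mathcal A^l$ from inside and outside by unions of boxes of side $n^{-2}$, and compare each box with the whole cube by \eqref{eq:holder}. The result is
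\begin{equation}\label{eq:factorial}
\rho_{2l}(\mathcal A^l)=\E\,\Upsilon^l+O(h^\gamma)+o(1),\qquad\Upsilon:=\frac3{nh^2}\sum_Ja(u_J)N_J(N_J-1).
\end{equation}
Here we used that the omitted tuples of intervals contribute $O_h(1/n)$ to $\E\Upsilon^l$.

For fixed $h$, all moments of $\Upsilon$ are bounded. We claim that its variance tends to zero. Group the intervals into blocks of $L$ consecutive ones. By Theorem \ref{thm:main}, the variance of the average of $N_J(N_J-1)$ over a block is within $o(1)$ of the same variance for $\mathrm{Sine}_1$, uniformly over the blocks. The latter tends to zero as $L\to\infty$, because distant points of $\mathrm{Sine}_1$ decorrelate. The claim follows from the triangle inequality in $L^2$.

Finally, by Theorem \ref{thm:main} and \eqref{eq:R2},
$$\E\Upsilon=\frac{\pi^2}6\int a(u)\varrho(u)^3\,du+O(h)+o(1)=\nu(A)+O(h)+o(1).$$
Let $n\to\infty$ and then $h\to0$ in \eqref{eq:factorial}. We find that $N_A$ converges, with all its moments, to a Poisson variable of mean $\nu(A)$. As this holds for all such $A$, the point process converges on $(-2,2)\times[0,\infty)$.

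\subsection{Small gaps near the edges}
Fix $x>0$ and put $t=x/\sqrt n$. Let $\mathcal D$ be the event that $\lambda_{j+1}-\lambda_j\le t$ for some $j$ with $|\lambda_j|\ge(2-\kappa)n$. We claim that for small $\kappa$,
\begin{equation}\label{eq:edge}
\P(\mathcal D)\le Cx^2\kappa+o(1),
\end{equation}
with $C$ independent of $\kappa$. Since $\int_{-2}^2(4-u^2)^{3/2}du=6\pi$, we have $\nu([-2,2]\times[0,x])=x^2/16$. So \eqref{eq:edge} completes the proof of Corollary \ref{cor:gap}.

Each minor $H^{(\{i\})}$ has an eigenvalue in $[\lambda_j,\lambda_{j+1}]$. Let $\mu_1\le\dots\le\mu_{n-1}$ be the eigenvalues of $H^{(\{1\})}$. The proof of \eqref{eq:manyrows}, Markov's inequality and symmetry among the rows give
$$\P(\mathcal D)\le C\,\P\big(|S_{\{1\}}(\mu_j+\ii t)|\le Ct\text{ for some $j$ with }|\mu_j|\ge(2-2\kappa)n\big)+o(1).$$
With probability $1-o(1)$, the minor satisfies the following.
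\begin{itemize}
\item It has the property in Lemma \ref{lemma:quadratic}, with $k=m=1$, $M=4$ and $r=2$.
\item No interval of length $t$ contains five of its eigenvalues. (Apply Lemma \ref{lemma:crowd} with $m=4$ to $O(n/t)$ intervals.)
\item Its norm is at most $(2+\kappa)n$, and each of the two intervals $\pm[(2-3\kappa)n,(2-2\kappa)n)$ contains at least seven eigenvalues. (Use the semicircle law and $\|X_n\|=(2+o(1))\sqrt n$.)
\end{itemize}

Condition on such a minor and on $x_{11}$, and fix $j$. Put $\phi(y)=(y-\mu_j)/((y-\mu_j)^2+t^2)$. If $|S_{\{1\}}(\mu_j+\ii t)|\le Ct$, then the imaginary and real parts of \eqref{eq:S} give
$$|\ell_j|\le Ct,\qquad|q-q_0|\le Ct,\qquad\text{where }q:=\sum_{i\ne j}\phi(\mu_i)\ell_i^2$$
and $q_0$ is a constant. Let $s_j$ be the fourth largest of the $|\phi(\mu_i)|$. By Lemma \ref{lemma:quadratic}, the probability of this event is at most
\begin{align*}
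C\,\E e^{-(\ell_j^2+(q-q_0)^2)/2t^2}&\le Ct\int_\R e^{-t^2\theta^2/2}\big|\E e^{-\ell_j^2/2t^2+\ii\theta q}\big|\,d\theta\\
&\le Ct^2\int_\R\frac{d\theta}{(1+|\theta|s_j)^2}+e^{-cn}\le\frac{Ct^2}{s_j}+e^{-cn}.
\end{align*}
At the lower edge, $\mu_{j+4},\dots,\mu_{j+7}$ are at distance at least $t$ from $\mu_j$. So $1/s_j\le2(\mu_{j+7}-\mu_j)$, and the sum of these bounds telescopes to $O(\kappa n)$. The upper edge is symmetric. Summing over $j$ gives $Ct^2\kappa n+o(1)$, which is \eqref{eq:edge}.

\appendix

\section{Proof of Lemma \ref{lemma:sparse}}\label{app:sparse}

We use induction on $r$, the case $r=0$ being trivial, and assume $\|A\|\le K$. If $\max_{j<r}\|x_j\|\ge L\|x_r\|$ for a large constant $L$, the claim follows from the induction hypothesis. So we may assume that $\|x_r\|=1$ and $\|x_j\|\le L$ for all $j$.

First fix such vectors, supported on a set $J_0$ with $|J_0|\le n/2$. Choose disjoint sets $J_1,\dots,J_r$ of size $\lfloor n/2r\rfloor$ outside $J_0$, and let $Z_i$ be the block of $X_n$ on $J_i\times J_{i-1}$. Let $Z_i'$ be independent copies. Form the alternating sum of $\sum_jA^jx_j$ over the $2^r$ ways of using $Z_i$ or $Z_i'$. Only the monomials involving every block survive. A walk of length at most $r$ which starts in $J_0$ and uses every block must visit $J_1,\dots,J_r$ in this order. So the alternating sum is
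$$y:=n^{-r/2}(Z_r-Z_r')\cdots(Z_1-Z_1')x_r .$$
By $r$ applications of the Cauchy--Schwarz inequality,
$$\P\Big(\Big\|\sum_jA^jx_j\Big\|\le c\Big)^{2^r}\le\P(\|y\|\le2^rc).$$
For a fixed vector $x$, the Paley--Zygmund and Chernoff inequalities give $\|(Z_i-Z_i')x\|\ge c'\sqrt n\|x\|$ with probability $1-e^{-c'n}$. So the right side is at most $re^{-c'n}$ if $c$ is small.

The admissible tuples $(x_0,\dots,x_r)$ supported on $\delta n$ coordinates have a net of any fixed small mesh with at most $\binom n{\lfloor\delta n\rfloor}C^{\delta n}$ points. For small $\delta$, a union bound over this net finishes the proof.

\section{Proof of Lemma \ref{lemma:rational}}\label{app:rational}

Let $\Omega$ be the union of the open unit discs centered at the points of $Z$. Its boundary has length at most $8\pi k$, and each of its components has diameter at most $8k$.

(1) For $D\ge2$, Cauchy's formula on $\partial\Omega$ gives $|\phi(x)|\le C_k\|\phi\|_*/D$. For $1\le D\le2$ there is nothing to prove. If $D<1$, let $\Omega'$ be the component containing $x$. The function $\phi(y)\prod_{z\in Z\cap\Omega'}(y-z)$ is holomorphic in $\Omega'$. By the maximum principle it is bounded by $(8k)^{4k}\|\phi\|_*$, which gives the claim.

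(2) We may assume $\phi\ne0$. By the maximum principle, $\|\phi\|_*=|\phi(x_0)|$ for some $x_0\in\partial\Omega$. There are $M+4k$ points of $\Sigma$ within distance $R+1$ of $x_0$, at mutual distances at least $2$. As $\phi$ has fewer than $4k$ zeros, at least $M$ of these points $x$ are at distance at least $1$ from every zero. For such an $x$, every zero $y$ and every pole $z$,
$$|x_0-y|\le(R+2)|x-y|,\qquad|x-z|\le(R+2)|x_0-z|.$$
Multiplying these inequalities gives $|\phi(x)|\ge(R+2)^{-8k}|\phi(x_0)|$.

\begin{thebibliography}{99}

\bibitem{BB} G. Ben Arous and P. Bourgade, {\it Extreme gaps between eigenvalues of random matrices}, Ann. Probab. 41 (2013).

\bibitem{Bo} P. Bourgade, {\it Extreme gaps between eigenvalues of Wigner matrices}, J. Eur. Math. Soc. 24 (2022).

\bibitem{BEYY} P. Bourgade, L. Erd\H{o}s, H.-T. Yau and J. Yin, {\it Fixed energy universality for generalized Wigner matrices}, Comm. Pure Appl. Math. 69 (2016).

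\bibitem{CJMS1} M. Campos, M. Jenssen, M. Michelen and J. Sahasrabudhe, {\it The singularity probability of a random symmetric matrix is exponentially small}, J. Amer. Math. Soc. 38 (2025).

\bibitem{CJMS2} M. Campos, M. Jenssen, M. Michelen and J. Sahasrabudhe, {\it The least singular value of a random symmetric matrix}, Forum Math. Pi 12 (2024).

\bibitem{CTV} K. Costello, T. Tao and V. Vu, {\it Random symmetric matrices are almost surely nonsingular}, Duke Math. J. 135 (2006).

\bibitem{DHLM} D. Dereudre, A. Hardy, T. Lebl\'e and M. Ma\"{\i}da, {\it DLR equations and rigidity for the Sine-beta process}, Comm. Pure Appl. Math. 74 (2021).

\bibitem{Er} L. Erd\H{o}s, {\it Universality of Wigner random matrices: a survey of recent results}, Russian Math. Surveys 66 (2011).

\bibitem{ESY} L. Erd\H{o}s, B. Schlein and H.-T. Yau, {\it Wegner estimate and level repulsion for Wigner random matrices}, Int. Math. Res. Not. (2010).

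\bibitem{FTW} R. Feng, G. Tian and D. Wei, {\it Small gaps of GOE}, Geom. Funct. Anal. 29 (2019).

\bibitem{Go} S. Gong, {\it The Spielman--Teng bound with the optimal exponential rate}, arXiv:2612.05941.

\bibitem{HC} H. He and G. Cheng, {\it The smallest singular value of a random sign matrix: the Spielman--Teng conjecture}, arXiv:2611.32090.

\bibitem{LSY} B. Landon, P. Sosoe and H.-T. Yau, {\it Fixed energy universality of Dyson Brownian motion}, Adv. Math. 346 (2019).

\bibitem{LYY} H. Liang, K. Yu and T. Yu, {\it Exponential singularity and rank bounds for random symmetric matrices}, arXiv:2610.39424.

\bibitem{MS} A. Maltsev and B. Schlein, {\it Average density of states of Hermitian Wigner matrices}, Adv. Math. 228 (2011).

\bibitem{Me} M. L. Mehta, {\it Random Matrices}, 3rd ed., Elsevier, 2004.

\bibitem{Mil} J. Milnor, {\it On the Betti numbers of real varieties}, Proc. Amer. Math. Soc. 15 (1964).

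\bibitem{Mi} N. Minami, {\it Local fluctuation of the spectrum of a multidimensional Anderson tight binding model}, Comm. Math. Phys. 177 (1996).

\bibitem{Ng} H. H. Nguyen, {\it On the least singular value of random symmetric matrices}, Electron. J. Probab. 17 (2012).

\bibitem{NTV} H. H. Nguyen, T. Tao and V. Vu, {\it Random matrices: tail bounds for gaps between eigenvalues}, Probab. Theory Related Fields 167 (2017).

\bibitem{OAI} OpenAI, {\it The sharp exponential rate of singularity for symmetric Bernoulli matrices}, preprint (2026), \url{github.com/openai/math}.

\bibitem{RV} M. Rudelson and R. Vershynin, {\it The Littlewood--Offord problem and invertibility of random matrices}, Adv. Math. 218 (2008).

\bibitem{RVHW} M. Rudelson and R. Vershynin, {\it Hanson--Wright inequality and sub-gaussian concentration}, Electron. Commun. Probab. 18 (2013).

\bibitem{SSS} A. Sah, J. Sahasrabudhe and M. Sawhney, {\it On the Spielman--Teng conjecture}, Geom. Funct. Anal. 35 (2025).

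\bibitem{TV} T. Tao and V. Vu, {\it The Wigner--Dyson--Mehta bulk universality conjecture for Wigner matrices}, Electron. J. Probab. 16 (2011).

\bibitem{Ti} K. Tikhomirov, {\it Singularity of random Bernoulli matrices}, Ann. of Math. 191 (2020).

\bibitem{Ver} R. Vershynin, {\it Invertibility of symmetric random matrices}, Random Structures Algorithms 44 (2014).

\bibitem{Zh} A. Zhang, {\it Quantitative gap universality for Wigner matrices}, preprint (2025).

\end{thebibliography}

\end{document}
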